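# Uniqueness in law for super-Brownian motion with density-dependent branching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniqueness in law for nonnegative solutions of $\partial_tu=\frac12\partial_x^2u+\sqrt{g(t,x,u)\,u}\,\dot W$ on the line. Here $\dot W$ is space-time white noise, and $g$ is bounded, bounded away from zero, and Hölder continuous in $u$ of any positive order. This settles, in law, a uniqueness problem stated by Mueller, Mytnik and Perkins, which was open even for smooth $g$.

## 1. Introduction

Consider
$$\partial_tu=\tfrac12\partial_x^2u+\sqrt{g(t,x,u)\,u}\;\dot W,\qquad u\ge0,\quad x\in\mathbb R.\tag{1}$$
This equation describes a critical branching population whose branching rate $g$ depends on the local density. It is the motivating example of Mytnik and Perkins [MP]. Mueller, Mytnik and Perkins [MMP] note that for $g(x,u)$ smooth, bounded and bounded away from zero, any kind of uniqueness "is unresolved except when $g$ is constant".

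### Previous results

For the stochastic heat equation with noise $\sigma(u)\dot W$, the known results fall into three groups.

* **Duality.** If $g$ does not depend on $u$, (1) describes the density of a superprocess, and uniqueness in law is classical [P]. Duality also handles $\sigma(u)=u^\alpha$ with $\frac12<\alpha<1$ [M], and certain coefficients given by power series [AT].
* **Pathwise uniqueness.** This holds when $\sigma$ is Hölder of order greater than $3/4$ [MP]. Li, Xiong and Yang [LXY] recently obtained the endpoint $3/4$. Below $3/4$, uniqueness in law can fail for signed solutions [MMP].
* **Nondegenerate noise.** When $\sigma$ is bounded away from zero, Han proved uniqueness in law for Hölder exponents above $2/3$ [H1], and then for all positive exponents [H2].

The coefficient in (1) vanishes at zero, is only $\frac12$-Hölder there, and has no known dual in general. None of these results covers it. The analogous problem on a finite set of sites was solved in [ABBP, BP].

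### The result

Let $g:[0,\infty)\times\mathbb R\times[0,\infty)\to[\lambda,\Lambda]$ be Borel, with $0<\lambda\le\Lambda<\infty$. Assume:

**(H)** For every $K$ there are $C_K<\infty$ and $\beta=\beta_K\in(0,1]$ such that
$$|g(t,x,r)-g(t,x,r')|\le C_K|r-r'|^\beta\qquad\text{for } t,r,r'\le K,\ x\in\mathbb R.$$

A *solution* is a nonnegative, continuous, adapted field $u_t(x)$ on a filtered probability space that satisfies the usual conditions and carries a white noise $W$. We require that $u$ be a.s. bounded on each $[0,T]\times\mathbb R$, and that $u_t(x)\,dx$ be a weakly continuous path of finite measures. For $\phi\in C_b^2$ we require
$$\langle u_t,\phi\rangle=\langle u_0,\phi\rangle+\tfrac12\int_0^t\langle u_s,\phi''\rangle ds+\int_0^t\!\!\int\phi\sqrt{gu}\;dW.$$
This includes the usual rapidly decreasing solutions. Their existence follows by standard approximation [S], so we are concerned only with uniqueness.

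**Theorem 1.** *Assume (H), and let $u_0\ge0$ be bounded, continuous and integrable. Then all solutions of (1) with initial value $u_0$ have the same law, and they are Markov. If $u_0$ has compact support, (H) is needed only for $|x|\le K$.*

No regularity in $(t,x)$ is assumed. We make no claim about pathwise uniqueness.

### The method

Röckner and Wang [RW] proved the log-Harnack inequality
$$P_t\log f(x)\le\log P_tf(y)+c_t\|\sigma_0^{-1}(x-y)\|^2$$
for equations whose state-dependent noise has a constant floor, $\sigma^*\sigma\ge\sigma_0^2$. Their idea is that the floor can pay for a displacement of the initial state, at a cost independent of the dimension. This smooths bounded measurable functions, uniformly along finite-dimensional approximations.

Their theorem needs Lipschitz, nondegenerate noise, but one step of our proof is a local analogue. We approximate (1) by particles and freeze the branching rate in a small space-time box. The bound $g\ge\lambda$ then supplies a floor, in the form of a cloud of independent particles. This cloud absorbs added particles at a cost of log-Harnack type (Section 3). Comparing boxes of successive sizes bounds the second differences of the particle semigroup (Sections 4 and 5). Semigroup interpolation then identifies the law of every solution (Section 6).

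Several ingredients are borrowed. Freezing at all scales comes from Schauder theory [W]. Trading approximation error against high derivatives follows [FP, DR]. The Poisson representation of branching processes is classical; see [KR]. Randomly shifted grids are used as in [NTV].

**Notation.** $S_t$ and $p_t$ are the Brownian semigroup and kernel, and $B(x,r)=[x-r,x+r]$. The parameter $N$ tends to infinity. A quantity is *negligible* if it is $O(N^{-D})$ for every $D$, uniformly in the times, points and configurations under consideration. An event holds *with high probability* (w.h.p.) if its complement has negligible probability.

We use two standard facts about solutions; see [P, §II.5]. First, $\langle u_t,1\rangle$ is a martingale whose supremum on bounded intervals has all moments. Second, for bounded Borel $\phi$ and $r\le t$,
$$\langle u_r,S_{t-r}\phi\rangle=\langle u_0,S_t\phi\rangle+\int_0^r\!\!\int S_{t-s}\phi\,\sqrt{gu}\;dW.\tag{2}$$

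## 2. Particle systems

A *configuration* $\eta$ is a finite sum of unit point masses on $\mathbb R$, and $|\eta|$ is its number of particles. Sums and products over $x\in\eta$ count multiplicity.

A *rate* is a Borel function $\gamma(t,x,\eta)\in[\lambda,\Lambda]$. In the $\gamma$-system, particles follow independent Brownian motions. A particle at $x$ dies at rate $N\gamma/2$ and splits in two at rate $N\gamma/2$. The process is constructed jump by jump. Its size is a martingale, and $E|\eta_t|^2\le|\eta|^2+N\Lambda(t-s)|\eta|$ when it starts from $\eta$ at time $s$.

For $x\in\eta$, put
$$\Delta_xF(\eta)=F(\eta+\delta_x)-2F(\eta)+F(\eta-\delta_x),\qquad 
\mathcal L_t^\gamma F(\eta)=\frac N2\sum_{x\in\eta}\gamma(t,x,\eta)\Delta_xF(\eta).$$
Given a horizon $T'$ and a Borel function $f$ with values in $[0,1]$, let $F_s^\gamma(\eta)=E_{s,\eta}f(\eta_{T'})$.

For a solution $u$, let $\Pi_t$ be, conditionally on the whole underlying space, a Poisson configuration of intensity $Nu_t(x)\,dx$. Let $\mathcal L_t^u$ be the operator above with $g(t,x,u_t(x))$ in place of $\gamma$. Write $\widetilde F(v)$ for the mean of $F$ under a Poisson configuration of intensity $Nv(x)\,dx$.

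**Lemma 2 (interpolation).** *Let $F=F^\gamma$ and $s\le t\le T'$.*

(a) *If $(\eta_r)$ is a $\gamma'$-system started from $\eta$ at time $s$, then*
$$EF_t(\eta_t)-F_s(\eta)=\int_s^tE\,(\mathcal L_r^{\gamma'}-\mathcal L_r^\gamma)F_r(\eta_r)\,dr.$$

(b) *For any solution $u$, the process $\widetilde F_t(u_t)-\int_0^t\mathcal R_r\,dr$ is a martingale, where*
$$\mathcal R_r=E\big[(\mathcal L_r^u-\mathcal L_r^\gamma)F_r(\Pi_r)\,\big|\,u_r\big].$$

*Proof.* Let $\mathbf S_t$ be the semigroup of independent Brownian particles without branching. Decomposition at the first jump and the Feynman–Kac formula give the backward equation
$$F_s=\mathbf S_{t-s}F_t+\int_s^t\mathbf S_{v-s}\mathcal L_v^\gamma F_v\,dv.\tag{3}$$
For Borel $\Psi$ with $|\Psi(\eta)|\le C(1+|\eta|)$, Itô's formula for $\mathbf S_{v-r}\Psi(\eta_r)$ gives
$$E\Psi(\eta_v)=E\,\mathbf S_{v-s}\Psi(\eta_s)+\int_s^vE\,\mathcal L_r^{\gamma'}\mathbf S_{v-r}\Psi(\eta_r)\,dr.\tag{4}$$
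Apply (4) to $\Psi=F_t$ with $v=t$. Apply it also to $\Psi=\mathcal L_v^\gamma F_v$ and integrate over $v\in[s,t]$. Adding the two identities and using (3) proves (a). Second moments justify Fubini's theorem.

For (b), it suffices to prove (4) with $\Pi$ and $\mathcal L^u$ in place of $\eta$ and $\mathcal L^{\gamma'}$, and with expectations restricted to an arbitrary event of $\mathcal F_s$. Both sides are integrals of $\Psi$ against finite signed measures that integrate $|\eta|$. Such measures are determined by the functions
$$\Psi_\varphi(\eta)=\prod_{x\in\eta}(1-\varphi(x)),\qquad0\le\varphi\le1.$$
We have $\mathbf S_t\Psi_\varphi=\Psi_{S_t\varphi}$ and $\widetilde\Psi_\varphi(u_r)=e^{-N\langle u_r,\varphi\rangle}$. Mecke's formula gives
$$E[\mathcal L_r^u\Psi_\varphi(\Pi_r)\mid u_r]=\tfrac12N^2\langle gu_r,\varphi^2\rangle e^{-N\langle u_r,\varphi\rangle}.$$
The required identity is therefore Itô's formula for $\exp(-N\langle u_r,S_{v-r}\varphi\rangle)$, using (2). ∎

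**Lemma 3 (concentration).** *Run a system with any rate for a time $t$. Let $\zeta$ be a subconfiguration of the initial state, and let $\zeta_t$ consist of its descendants.*

(a) *For an interval $I$, possibly $\mathbb R$, put*
$$n=\langle\zeta,S_t1_I\rangle,\qquad d=1+\frac{N\Lambda}2\int_0^t\|S_r1_I\|_\infty dr.$$
*Then for $0<\vartheta\le1$ and $z>0$,*
$$P\big(|\zeta_t(I)-n|>\vartheta n+z\big)\le2e^{-\vartheta z/(8d)}.$$
*Moreover $d\le1+N\Lambda\min(t,|I|\sqrt t)$.*

(b) *The probability that some line of descent from $\zeta$ moves a distance $r$ from its starting point by time $t$ is at most $4|\zeta|e^{-r^2/(2t)}$.*

*Proof.* (a) Let $a=\pm\vartheta/(4d)$, and set
$$c(r)=a\Big(1-a\frac{N\Lambda}2\int_0^{t-r}\|S_v1_I\|_\infty dv\Big)^{-1},\qquad \varphi_r=c(r)S_{t-r}1_I.$$
Each particle contributes
$$\frac{c'(r)S_{t-r}1_I+N\gamma\varphi_r^2/2}{1+\varphi_r}\le0$$
to the relative drift of $\prod_{y\in\zeta_r}(1+\varphi_r(y))$. This product is thus a nonnegative supermartingale, and
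$$E(1+a)^{\zeta_t(I)}\le\exp\frac{an}{1-a(d-1)}.$$
Markov's inequality for each sign of $a$ gives the two tail bounds. The bound on $d$ follows from $\|S_r1_I\|_\infty\le\min(1,|I|/\sqrt r)$.

(b) Stop each line when it first moves a distance $r$. Since branching is critical, the expected number of stopped lines is $|\zeta|$ times the corresponding probability for one Brownian motion. ∎

### The main estimate

Fix $T\le K$ and $\delta\in(0,1/10)$. Put $\varepsilon=N^{-2/3}$ and partition $\mathbb R$ into *cells* $[i\varepsilon,(i+1)\varepsilon)$. Let $I(x)$ be the cell containing $x$, and put $\hat u(x,\eta)=\eta(I(x))/(N\varepsilon)$. From now on,
$$\gamma(t,x,\eta)=\begin{cases}g(t,x,\hat u(x,\eta)\wedge K),&t\le T,\\ \lambda,&t>T,\end{cases}
\qquad T'=T+N^{-\delta},\qquad F=F^\gamma.\tag{5}$$

**Theorem 4.** *For all large $N$, all Borel $f$ with values in $[0,1]$, all $s\le T$ and all $|\eta|\le N^2$,*
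$$\sum_{x\in\eta}|\Delta_xF_s(\eta)|\le N^{-2+6\delta}|\eta|.$$

The next three sections prove this theorem.

## 3. Absorbing added particles

Finite signed measures on configurations form a commutative algebra under convolution, which corresponds to superposition of configurations. We write convolution as a product. Its unit $\mathbf1$ is the point mass at the empty configuration. The total variation norm $\|\cdot\|$ is submultiplicative. We identify a probability density on $\mathbb R$ with the law of a single particle having that density.

Let $\nu$ and $\pi>0$ be probability densities. The density of $\nu\pi^m$ with respect to $\pi^{m+1}$ is $\frac1{m+1}\sum_i\nu(z_i)/\pi(z_i)$. Relative entropy is at most the variance of this density. Hence, for bounded $\Phi>0$,
$$\int\log\Phi\;d(\nu\pi^m)\le\log\int\Phi\;d\pi^{m+1}+\int\frac{(\nu(z)-\pi(z))^2}{(m+1)\pi(z)}\,dz.$$
This is a log-Harnack inequality of the form in [RW], with the intensity $(m+1)\pi$ in the role of $\sigma_0^2$. By Pinsker's inequality,
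$$\|(\nu-\pi)\pi^m\|\le\Big(\frac2{m+1}\int\frac{\nu(z)^2}{\pi(z)}\,dz\Big)^{1/2}.$$

Put $\mathcal B_m=\big(\frac{\pi+\pi^2}2\big)^m=\pi^m\big(\frac{\mathbf1+\pi}2\big)^m$. A binomial$(m,\frac12)$ law differs from its unit shift by at most $C/\sqrt{m+1}$ in total variation. So $\|(\pi-\mathbf1)\mathcal B_m\|\le C/\sqrt{m+1}$. Combining the two bounds,
$$\|(\nu-\mathbf1)\mathcal B_m\|\le\frac C{\sqrt{m+1}}\Big(\int\frac{\nu(z)^2}{\pi(z)}\,dz\Big)^{1/2}.\tag{6}$$

**Lemma 5.** *Consider a rate $\gamma_0(t,y)\in[\lambda,\Lambda]$ that does not depend on the configuration. Let $P_y$ be the law at time $s+\ell^2$ of the system started from one particle at $(s,y)$. Put $b=N\ell^2$. For $n\ge0$, $y_1,\dots,y_n\in B(x,\ell)$ and $k\ge1$,*
$$\|(P_x-\mathbf1)^kP_{y_1}\cdots P_{y_n}\|\le C_k\big((1+b)^2+nb\big)^{-k/2},$$
*where $C_k$ depends only on $k,\lambda,\Lambda$.*

*Proof.* Rescale so that $x=0$, the time interval is $[0,2]$, and $|y_i|\le2$. Deaths and splits then each occur at a rate $a(t,y)\in[\lambda b/4,\Lambda b/4]$. Put $\varkappa=1/(1+b)$.

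*Reduction to surviving particles.* The probability $\rho(t,y)$ of having descendants at time $2$ is the mild solution of $-\partial_t\rho=\frac12\rho''-a\rho^2$ with $\rho(2,\cdot)=1$. Comparison with constant rates gives $c\varkappa\le\rho\le C\varkappa$ for $t\le1$. In particular $a\rho\le C$ there.

For $t\le1$, start one particle at $(t,y)$. Let $R_{t,y}$ be the law of the configuration of those particles at time $1$ that have descendants at time $2$. To obtain $P_y$ from $R_{0,y}$, replace each particle independently by its progeny, conditioned to be nonempty. This operation preserves convolution and contracts total variation. It therefore suffices to prove the lemma for $R_{0,y}$.

The branching equation for $Y_{t,y}=R_{t,y}-\mathbf1$ is
$$Y_{t,y}=\bar\rho_{t,y}(\nu_{t,y}-\mathbf1)+\int_t^1\!\!\int p_{r-t}(y-z)\,a(r,z)\,Y_{r,z}^2\,dz\,dr.\tag{7}$$
Here the number $\bar\rho_{t,y}$ and the probability density $\nu_{t,y}$ are defined by $\bar\rho_{t,y}\nu_{t,y}(z)=p_{1-t}(y-z)\rho(1,z)$. Tested against $\Psi_\varphi$, (7) is the usual equation for the generating functional.

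*The floor.* Let $R^+$ be the restriction of $R$ to nonempty configurations, so that $Y=R^+-\rho\mathbf1$. By (7), $R^+$ solves a linear heat equation with killing rate $2a\rho\le C$ and nonnegative source $a(R^+)^2$. The Feynman–Kac formula gives
$$R_{t,y}^+\ge c\varkappa\,p_{1-t}(y-\cdot)+cb\int_t^1\!\!\int p_{r-t}(y-z)(R^+_{r,z})^2\,dz\,dr.$$
Take $\pi=p_{3/4}$. For $t\le1/10$ and $|y|\le2$, the first term is at least $c\varkappa\pi$. Inserting this bound in the second term gives
$$R_{0,y}\ge\alpha\,\frac{\pi+\pi^2}2\quad\text{for }|y|\le2,\qquad\alpha=cb\varkappa^2\le\tfrac12.\tag{8}$$

*Absorbing one particle.* We have $\bar\rho_{t,y}\le C\varkappa$ and $\nu_{t,y}\le Cp_{1-t}(y-\cdot)$. Gaussian integration gives
$$\Big(\int\frac{p_{1-t}(y-z)^2}{\pi(z)}dz\Big)^{1/2}\le\frac{Ce^{y^2/(1+2t)}}{(1-t)^{1/4}},\qquad\int p_t(y)e^{y^2/(1+2t)}dy=\sqrt{1+2t}.$$
Let $h(t)=\int p_t(y)\|Y_{t,y}\mathcal B_m\|\,dy$, with $h(0)=\|Y_{0,0}\mathcal B_m\|$. Since $a\|Y\|=2a\rho\le C$, equations (6) and (7) yield
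$$h(t)\le\frac{C\varkappa}{\sqrt{m+1}}(1-t)^{-1/4}+C\int_t^1h(r)\,dr.$$
By Gronwall's lemma, $\|Y_{0,0}\mathcal B_m\|\le C\varkappa/\sqrt{m+1}$.

By (8), $R_{0,y_1}\cdots R_{0,y_n}$ is a mixture of probability laws having $\mathcal B_m$ as a convolution factor, where $m$ is binomial$(n,\alpha)$. Since $E\frac1{m+1}\le\min\big(1,\frac1{(n+1)\alpha}\big)$,
$$\|Y_{0,0}R_{0,y_1}\cdots R_{0,y_n}\|\le C\big((1+b)^2+(n+1)b\big)^{-1/2}.$$
For general $k$, divide the $y_i$ into $k$ groups of size at least $\lfloor n/k\rfloor$. Apply this bound to each group and multiply. ∎

## 4. Weights

Lemma 5 uses only the particles near $x$. The error made by freezing the rate involves a larger region, which may contain many more particles. We control this imbalance by a weight that is small on average in every configuration.

Fix $\kappa\in(0,\delta/8)$, to be chosen last. Put
$$A=\lceil N^\kappa\rceil,\qquad\ell_j=\varepsilon A^j,\qquad j_*=\min\{j:\ell_j\ge1\}\le1+1/\kappa.$$
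**Exponents denoted $C_q$ depend only on the integer $q$, and never on $\kappa$.** Multiplicative constants may depend on all fixed parameters. For large $N$ they can be absorbed into a factor $A$.

Let $V=(V_j)_{j\ge0}$ be positive, nondecreasing and eventually constant. Define
$$\Theta_{q,k}[V]=V_k\max_{\substack{E\subset\{k,k+1,\dots\}\\|E|\le q}}\ \prod_{j\in E}\frac{V_{j+1}}{V_j},\qquad w_q[V]=\frac{\Theta_{q,0}[V]}{V_0}\ge1.$$
Directly from the definition,
$$\Theta_{q,k+1}\le\Theta_{q+1,k},\qquad\Theta_{q,k}\le V_kw_q.\tag{9}$$
Call $V$ and $V'$ *$k$-close* if $V_j'\le AV_{j+1}$ and $V_j\le AV_{j+1}'$ for all $j\ge k$.

**Lemma 6.** *If $V$ and $V'$ are $k$-close, then $\Theta_{q,k}[V']\le A^{2q+1}\Theta_{3q+1,k}[V]$.*

*Proof.* Given $E$, add to it each $j\ge k$ such that $j+1\in E$ and $j-1\in E\cup\{k-1\}$. This can only increase the product. The resulting expression telescopes to
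$$V'_{b_0}\prod_{i=1}^r\frac{V'_{b_i}}{V'_{a_i}},\qquad r\le q,\quad b_0\ge k,\quad b_{i-1}+2\le a_i<b_i.$$
By closeness, this is at most
$$A^{2q+1}V_{b_0+1}\prod_{i=1}^r\frac{V_{b_i+1}}{V_{a_i-1}}=A^{2q+1}V_k\prod_{j\in E'}\frac{V_{j+1}}{V_j}.$$
Here $E'$ is the disjoint union of the integer intervals $[k,b_0]$ and $[a_i-1,b_i]$. It lies in $\{k\}\cup(E+\{-1,0,1\})$, so $|E'|\le3q+1$. ∎

For $x\in\mathbb R$ and a configuration $\eta$, set
$$V_j(x,\eta)=\min\Big\{\frac{\eta(B(x,\ell_j))}N,\ \ell_j\Big\}+\ell_j^2+\frac1N\quad\text{for }j<j_*,$$
and $V_j=3$ for $j\ge j_*$. Write $\Theta_{q,k}(x,\eta)$ and $w_q(x,\eta)$ for the quantities associated with this sequence.

**Lemma 7.** *For each $q$ and all large $N$, the following hold for every $\eta$.*

(a) $\displaystyle\sum_{y\in\eta}w_q(y,\eta)\le A^{C_q}|\eta|$.

(b) *If $k<j_*$ and $\eta'\le\eta$ is carried by $B(x,\ell_k)$, then*
$$\frac1N\sum_{y\in\eta'}w_q(y,\eta)\le A^{C_q}\Big(1+\frac{|\eta'|}{N\ell_k}\Big)\Theta_{9q+4,k}(x,\eta).$$

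*Proof.* Put $\mu=\eta/N$ and $\mu'=\eta'/N$, taking $\eta'=\eta$ in (a). Let $\omega$ be uniform on $[0,\ell_{j_*})$. The grids $\omega+\ell_j\mathbb Z$ define nested partitions into intervals. Let $D_j(y)$ be the level-$j$ interval containing $y$.

Put $\bar\mu(D)=\min(\mu(D),|D|)$. Define $\widetilde V_j(y)=\bar\mu(D_j(y))+\ell_j^2+1/N$ for $j<j_*$, and $\widetilde V_j=3$ otherwise. For $y\in\eta$,
$$\frac{\widetilde V_{j+1}(y)}{\widetilde V_j(y)}\le3A^2\,\frac{\bar\mu(D_{j+1}(y))}{\bar\mu(D_j(y))}.\tag{10}$$

Call $y$ *good* if $B(y,2\ell_j)\subset D_{j+1}(y)$ for all $j<j_*$. Each $y$ is good with probability at least $1-4j_*/A\ge1/2$. For good $y$ we have $\widetilde V_j(y)\le V_j(y,\eta)\le\widetilde V_{j+1}(y)$. With $p=3q+1$, Lemma 6 gives
$$\int w_q(y,\eta)\,\mu'(dy)\le2A^{2q+1}E_\omega\int_{\text{good}}w_p[\widetilde V(y)]\,\mu'(dy).\tag{11}$$

The set function $\psi(D)=\bar\mu(D)+\mu'(D)$ is superadditive. We claim that for a level-$k$ interval $D$ and $E\subset\{0,\dots,k-1\}$,
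$$\int_D\prod_{j\in E}\frac{\bar\mu(D_{j+1}(y))}{\bar\mu(D_j(y))}\,\mu'(dy)\le(3A)^{|E|}\psi(D).\tag{12}$$
We use induction on $k$, the case $k=0$ being trivial. If $k-1\notin E$, superadditivity gives the inductive step. If $k-1\in E$, consider a child $D'$ of $D$ with $\mu(D')>0$.

* If $\mu(D')\le|D'|$, then $\psi(D')\le2\bar\mu(D')$.
* Otherwise $\bar\mu(D)/\bar\mu(D')\le A$.

Summing over the at most $A$ such children,
$$\sum_{D'}\frac{\bar\mu(D)}{\bar\mu(D')}\psi(D')\le2A\bar\mu(D)+A\psi(D)\le3A\psi(D).$$
This proves (12).

Now split the products defining $w_p$ at an index $k\le j_*$. The terms $\widetilde V_j$ with $j\ge k$ are constant on $D$. There are at most $2^{j_*}$ choices for the set of lower indices. Thus (10) and (12) give
$$\int_Dw_p[\widetilde V]\,d\mu'\le A^{C_q}\,\psi(D)\,\frac{\Theta_{p,k}[\widetilde V]}{\widetilde V_k}.\tag{13}$$

For (a), take $k=j_*$. The last fraction equals $1$, and $\psi(D)\le2\mu(D)$. Sum over $D$ and use (11).

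For (b), at most three level-$k$ intervals meet $B(x,\ell_k)$. Each satisfies $\psi(D)\le(2+\mu'(\mathbb R)/\ell_k)\widetilde V_k$. Only those containing a good point $y\in B(x,\ell_k)$ contribute to (11). For such $y$ and $k\le j<j_*$,
$$D_j(y)\subset B(x,\ell_{j+1}),\qquad B(x,\ell_j)\subset D_{j+1}(y).$$
So $\widetilde V(y)$ and $V(x,\eta)$ are $k$-close. Applying Lemma 6 to (13) finishes the proof. ∎

## 5. Proof of Theorem 4

Put $H(s,x,\eta)=N^2|\Delta_xF_s(\eta)|\le2N^2$ and $c_0=\beta\delta/4$. The following proposition improves any weighted bound on $H$ by a power of $N$.

**Proposition 8.** *Fix $q\ge0$ and $R\ge1$, and put $q'=27q+15$. For large $N$, suppose that*
$$H(t,y,\eta)\le M\,w_q(y,\eta)\qquad\text{whenever }t\le T,\ y\in\eta,\ |\eta|\le3RN^2.$$
*Then, whenever $s\le T$, $x\in\eta$ and $|\eta|\le RN^2$,*
$$H(s,x,\eta)\le\big(N^{5\delta}+A^{C_q}N^{-c_0}M\big)\,w_{q'}(x,\eta).$$

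*Proof.* Fix $s,x,\eta$. Write $\eta^-=\eta-\delta_x$, $B_j=B(x,\ell_j)$ and $V_j=V_j(x,\eta)$. Let $J$ be the largest index with $\ell_J\le N^{-\delta}$. Then $J+1<j_*$ and $s+\ell_J^2\le T'$.

Define the mean density and the frozen rate by
$$m(t,y)=\frac{\langle\eta^-,S_{t-s}1_{I(y)}\rangle}{N\varepsilon},\qquad
\gamma_0(t,y)=\begin{cases}g(t,y,m(t,y)\wedge K),&t\le T,\\\lambda,&t>T.\end{cases}$$
For $0\le j\le J$, let $\gamma^{(j)}$ equal $\gamma_0$ on $[s,s+\ell_j^2]\times B_{j+1}$ and $\gamma$ elsewhere. Let $\gamma^{(-1)}=\gamma$. With $Z_\xi$ Poisson of mean $\xi$, put
$$G_j(\xi)=E\,F_s^{\gamma^{(j)}}(\eta^-+Z_\xi\delta_x).$$
Then
$$G_j''(0)=\Delta_xF_s^{\gamma^{(j)}}(\eta),\qquad|G_j^{(k)}|\le2^k.$$
Our goal is to bound $N^2|G_{-1}''(0)|$.

Set $\sigma_{-1}=1$ and $\sigma_j^2=1+N^2\ell_j^2V_j$ for $0\le j\le J$. This sequence is nondecreasing. Since $\ell_j^2+1/N\le V_j\le3\ell_j$ and $N^2\ell_j^3\ge1$,
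$$\tfrac12(1+N\ell_j^2)\le\sigma_j\le2N\min(V_j,\ell_j^{3/2}).\tag{14}$$

**Step 1: smoothness.** *For $0\le j\le i\le J$, there is a function $G_{i,j}$ with*
$$|G_{i,j}^{(k)}|\le C_k\sigma_j^{-k}\qquad(k\ge1)\tag{15}$$
*such that $\sup_{[0,\sigma_j]}|G_i-G_{i,j}|$ and $|G_i''(0)-G_{i,j}''(0)|$ are negligible.*

Call a particle *inner* if it descends from an initial particle in $B_j$, including the added ones. Modify the $\gamma^{(i)}$-system on $[s,s+\ell_j^2]$ as follows. Inner particles use the rate $\gamma_0$ everywhere. The other particles form an independent $\gamma^{(i)}$-system that ignores the inner ones. Afterwards all particles evolve together with rate $\gamma^{(i)}$. Define $G_{i,j}$ using this modified system.

The two systems can be coupled to agree until an inner particle leaves $B(x,\ell_{j+1}/2)$. Indeed, rates inside $B_{j+1}$ are frozen, and the cell of a point outside $B_{j+1}$ does not meet this smaller ball. If $z$ particles are added, Lemma 3(b) bounds the probability of disagreement by $4(|\eta|+z)e^{-cA^2}$. This proves both approximation statements, because the second derivative at zero involves only $z=0,1,2$.

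Let $y_1,\dots,y_n$ be the particles of $\eta^-$ in $B_j$. By independence, there is a function $\Phi$ with values in $[0,1]$, not depending on $\xi$, such that
$$G_{i,j}(\xi)=\int\Phi\;d\big(e^{\xi(P_x-\mathbf1)}P_{y_1}\cdots P_{y_n}\big).$$
The convolution exponential is a probability measure. With $b=N\ell_j^2$, we have $\sigma_j^2\le1+(n+2)b+b^2=(1+b)^2+nb$. Lemma 5 now gives (15).

**Step 2: the cost of freezing.** *For $0\le j\le J$ and $0\le\xi\le\sigma_j$,*
$$|G_j(\xi)-G_{-1}(\xi)|\le A^{C_q}N^{-c_0}M\,\ell_j^2\,\Theta_{q'-1,j}(x,\eta)+\text{negligible}.\tag{16}$$

Put $L=\ell_j$ and $\theta=N^{-\delta/4}$, so that $L\le\theta^4$. Let $\eta_t$ be the $\gamma^{(j)}$-system started from $\eta^-+Z_\xi\delta_x$. Let $\eta_t'$ consist of its particles in $B_{j+1}$ at which $\gamma\ne\gamma_0$. Lemma 2(a) gives
$$|G_j(\xi)-G_{-1}(\xi)|\le\int_s^{(s+L^2)\wedge T}E\,\frac1{2N}\sum_{y\in\eta_t'}|\gamma-\gamma_0|\,H(t,y,\eta_t)\,dt.\tag{17}$$

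Fix $t$ in this interval. Write $\eta_t=\eta_t^b+\eta_t^e$, where the two terms are the descendants of $\eta^-$ and of the added particles. Let $n_i=\eta^-(B_i)$, and let $n_i'$ count the descendants of these $n_i$ particles at time $t$. By Lemma 3, (14) and the Poisson tail bound, all of the following hold w.h.p.

1. No line of descent has moved more than $\ell_{j+1}$.
2. $Z_\xi\le\sqrt A\,\sigma_j$, $\ |\eta_t^e|\le C\sqrt A\,\sigma_j$, and $|\eta_t|\le3RN^2$.
3. $|n_i'-n_i|\le n_i/2+\sqrt A(1+NL^2)$ for $j<i\le j_*$.
4. $|\hat u(y,\eta_t^b)-m(t,y)|\le\theta m(t,y)+\theta$ for all $y\in B_{j+1}$.
5. If $t-s\ge\theta L^2$, then $\hat u(y,\eta_t^e)\le3\theta$ for all $y\in B_{j+1}$.

For items 4 and 5, apply Lemma 3(a) to each of the polynomially many cells, with $\vartheta=\theta$ and $z=\theta N\varepsilon$. Then
$$\vartheta z/d\ge c\theta^2\min(N^{1/3},L^{-1})\ge cN^{\delta/2}.$$
In item 5, given $Z_\xi\le\sqrt A\sigma_j$, the mean of $\hat u(y,\eta_t^e)$ is at most
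$$\frac{Z_\xi}{N\sqrt{t-s}}\le2\sqrt{AL/\theta}\le\theta.$$

The exceptional event contributes negligibly to (17), by Cauchy–Schwarz and the bound $H\le2N^2$. We work on its complement and draw three conclusions.

*The sequences $V$ and $V'=V(x,\eta_t)$ are $(j+1)$-close.* For $j<i<j_*$, item 1 gives
$$\eta_t(B_i)\le n'_{i+1}+|\eta_t^e|,\qquad n_i'\le\eta_t(B_{i+1}).$$
Items 2 and 3 and (14) then give $V_i'\le C\sqrt A\,V_{i+1}$ and $V_i\le C\sqrt A\,V_{i+1}'$. For $i\ge j_*$ there is nothing to prove.

*We have $|\eta_t'|\le CN\ell_{j+1}$.* At a particle of $\eta_t'$, either $m<K$ or $\hat u<K$. By item 4, its cell contains at most $(2K+1)N\varepsilon$ particles of $\eta_t^b$. Also $|\eta_t^e|\le CN\ell_{j+1}$, by item 2 and (14).

*If $t-s\ge\theta L^2$, then $|\gamma-\gamma_0|\le C\theta^\beta$ on $B_{j+1}$.* Items 4 and 5 give $|\hat u-m|\le\theta m+4\theta$. Hence $|\hat u\wedge K-m\wedge K|\le C\theta$, and (H) applies.

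By the first two conclusions, Lemma 7(b), Lemma 6 and (9),
$$\frac1N\sum_{y\in\eta_t'}w_q(y,\eta_t)\le A^{C_q}\Theta_{27q+13,\,j+1}(x,\eta)\le A^{C_q}\Theta_{q'-1,\,j}(x,\eta).$$
Insert this and the hypothesis $H\le Mw_q$ into (17). Bound $|\gamma-\gamma_0|$ by $\Lambda$ when $t-s<\theta L^2$, and by $C\theta^\beta$ afterwards. The time integral contributes at most $CL^2\theta^\beta=CL^2N^{-c_0}$. This proves (16).

**Step 3: summing over scales.** For $j\ge1$, (9) gives
$$\ell_j^2\,\Theta_{q'-1,j}\le A^2\ell_{j-1}^2V_{j-1}w_{q'}\le A^2N^{-2}\sigma_{j-1}^2w_{q'}.$$
The final bound also holds for $j=0$, because $\ell_0^2V_0\le3N^{-2}$. Applying (16) at levels $j$ and $j-1$, we obtain for $0\le j\le J$
$$\sup_{[0,\sigma_{j-1}]}|G_j-G_{j-1}|\le N^{-2}\sigma_{j-1}^2\,\mathcal E,\qquad\mathcal E=1+A^{C_q}N^{-c_0}Mw_{q'}(x,\eta).$$

For $D\in C^k[0,a]$ with $k\ge3$, Taylor's formula and the equivalence of norms on polynomials of degree less than $k$ give
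$$|D''(0)|\le C_k\big(a^{-2}\|D\|_\infty+a^{k-2}\|D^{(k)}\|_\infty\big).$$
Take $a=\sigma_{j-1}/A$, and fix $k$ with $\kappa(k-2)\ge3$. Use $D=G_{j,j-1}-G_{j-1,j-1}$ if $j\ge1$, and $D=G_0-G_{-1}$ if $j=0$. Step 1 then yields
$$N^2|G_j''(0)-G_{j-1}''(0)|\le CA^2\mathcal E.$$
At the top scale, Step 1 and (14) give
$$N^2|G_J''(0)|\le CN^2\sigma_J^{-2}+1\le C\ell_J^{-4}\le CA^4N^{4\delta}.$$
There are at most $j_*$ scales, and $A^5\le N^\delta$ for large $N$. Summing proves the proposition. ∎

**Completion of the proof of Theorem 4.** Let $n=\lceil4/c_0\rceil$, $q_0=0$ and $q_{i+1}=27q_i+15$. These numbers do not depend on $\kappa$. We can therefore choose $\kappa$ so small that, for large $N$, all the factors $A^{C_{q_i}}$ with $i\le n$ in Proposition 8 and Lemma 7(a) are at most $N^{c_0/2}$.

Start from the trivial bound $M_0=2N^2$. Apply Proposition 8 successively with $R=3^{n-1},\dots,3,1$. The constants satisfy
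$$M_{i+1}\le N^{5\delta}+N^{-c_0/2}M_i,$$
so $M_n\le3N^{5\delta}$. For $|\eta|\le N^2$, Lemma 7(a) now gives
$$\sum_{x\in\eta}H(s,x,\eta)\le3N^{5\delta+c_0/2}|\eta|\le N^{6\delta}|\eta|.\qquad∎$$

## 6. Proof of Theorem 1

Let $u$ be a solution. Fix $T$, a nonnegative $\phi\in C_b(\mathbb R)$, and $K>T\vee\|u_0\|_\infty$. Put
$$\tau=\inf\{t:\sup_xu_t(x)>K\}.$$
Then $P(\tau\le T)\to0$ as $K\to\infty$. Use the system (5) with $\delta=\beta/100$ and $f=\Psi_{\phi/N}$.

On $[T,T']$ the particles are independent. Hence $F_T=\Psi_{v_N/N}$ for some function $v_N$, and the branching equation gives
$$0\le v_N\le\|\phi\|_\infty,\qquad|v_N-S_{N^{-\delta}}\phi|\le\tfrac\lambda2\|\phi\|_\infty^2N^{-\delta}.$$
It follows that
$$\widetilde F_T(u_T)=e^{-\langle u_T,v_N\rangle}\longrightarrow e^{-\langle u_T,\phi\rangle}\quad\text{in }L^1.\tag{18}$$

**Step 1: the empirical density is accurate.** Call a particle $x\in\Pi_t$ *bad* if
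$$|u_t(x)-\hat u(x,\Pi_t)|>2N^{-1/8}+K\varepsilon/\sqrt t.$$
We claim that the expected number of bad particles on $\{t<\tau\}$ is negligible, uniformly in $0<t\le T$.

By (2), on this event $u_t=S_tu_0+X_t$ almost everywhere, where
$$X_t(x)=\int_0^{t\wedge\tau}\!\!\int p_{t-s}(x-y)\sqrt{gu}\;dW.$$
Let $p\ge2$. The Burkholder–Davis–Gundy and Minkowski inequalities give
$$\|X_t(\cdot+z)-X_t\|_{L^p(P\otimes dx)}^2\le C_p\int_0^t\|p_{t-s}(\cdot+z)-p_{t-s}\|_2^2\;\|u_s1_{s<\tau}\|_{L^{p/2}(P\otimes dx)}\,ds\le C_p'|z|.$$
The last step uses $u_s\le K$ before $\tau$ and $E\langle u_s,1\rangle=\langle u_0,1\rangle$.

Let a bar denote averaging over cells. Then $E\int|X_t-\bar X_t|^p\,dx\le C_p\varepsilon^{p/2}$. Since $p$ is arbitrary and $\varepsilon^{1/2}=N^{-1/3}$,
$$\int P\big(|X_t(x)-\bar X_t(x)|>N^{-1/8}\big)\,dx\quad\text{is negligible.}$$
Also $|S_tu_0-\overline{S_tu_0}|\le K\varepsilon/\sqrt t$.

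By Mecke's formula, the cell count seen from a particle at $x$ is $1$ plus a Poisson variable of mean $N\varepsilon\bar u_t(x)\le KN^{1/3}$. After division by $N\varepsilon=N^{1/3}$, it is within $N^{-1/8}$ of $\bar u_t(x)$ w.h.p. Integrating these bounds against the intensity $Nu_t(x)\,dx$, which has density at most $NK$ and expected mass $O(N)$, proves the claim.

**Step 2: the error in Lemma 2(b) vanishes.** Each particle contributes at most $\Lambda N$ to $|(\mathcal L_t^u-\mathcal L_t^\gamma)F_t(\Pi_t)|$. So on $\{t<\tau\}$ the bad particles contribute negligibly in expectation. The event $|\Pi_t|>N^2$ also contributes negligibly, because $|\Pi_t|/N$ has bounded moments of all orders.

For the remaining particles, (H) and Theorem 4 give
$$E\big[|\mathcal R_t|\,1_{t<\tau}\big]\le C\big(N^{-1/8}+\varepsilon/\sqrt t\big)^\beta N^{6\delta}+\text{negligible}.$$
Since $6\delta<\beta/8$,
$$E\int_0^{T\wedge\tau}|\mathcal R_t|\,dt\longrightarrow0.\tag{19}$$

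**Step 3: identification of the law.** Fix $s\le T$. Round $(\tau\vee s)\wedge T$ up by at most $N^{-3}$, to a stopping time $\tau_N\le T$ with finitely many values. Optional sampling in Lemma 2(b) gives
$$E[\widetilde F_{\tau_N}(u_{\tau_N})\mid\mathcal F_s]-\widetilde F_s(u_s)=E\Big[\int_s^{\tau_N}\mathcal R_t\,dt\,\Big|\,\mathcal F_s\Big].$$
The right side tends to zero in $L^1$, by (19) and the bound $|\mathcal R_t|\le\Lambda N^2\langle u_t,1\rangle$. Moreover $\tau_N=T$ on $\{\tau>T\}$. Together with (18), this gives
$$\limsup_{N\to\infty}E\Big|E\big[e^{-\langle u_T,\phi\rangle}\mid\mathcal F_s\big]-\widetilde F_s(u_s)\Big|\le P(\tau\le T).\tag{20}$$

The functional $\widetilde F_s$ depends on $N,K,T,\phi$ and $g$, but not on the solution. Letting $K\to\infty$ shows that the conditional expectation in (20) is an $L^1$ limit of functions of $u_s$. Laplace functionals determine the law of a random measure, so $u$ is Markov.

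Now suppose that two solutions have the same joint law at times $0=t_0<\dots<t_n=s$. Multiply the expression inside the absolute value in (20) by a bounded function of $(u_{t_0},\dots,u_{t_n})$, and take expectations. The terms containing $\widetilde F_s$ agree for the two solutions. Letting $N\to\infty$ and then $K\to\infty$ shows that the joint laws also agree at times $t_0,\dots,t_n,T$. By induction and continuity, the solutions have the same law.

**Step 4: compactly supported data.** Suppose that $u_0$ has compact support and that (H) holds only for $|x|\le K$. In (5) and in $\gamma_0$, replace the spatial argument of $g$ by its projection onto $[-K,K]$. Let $\tau$ also stop when the support of $u_t$ leaves $[-K,K]$. The proof above is unchanged, provided that $P(\tau\le T)\to0$ still holds. This is the usual compact support property, whose proof we recall.

Choose a smooth $\chi>0$ that equals $1$ on $(-\infty,0]$ and $z^{-2}$ for $z\ge2$. Then $\chi''\le\lambda C_0\chi^2$ for some $C_0$. For $a>0$, the function
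$$v(x)=C_0a^{-2}\chi((K-x)/a)$$
satisfies $v''\le\lambda v^2$. By Itô's formula, $1-e^{-\langle u_t,v\rangle}$ is a nonnegative supermartingale. Hence
$$P\big(\sup_t\langle u_t,v\rangle>1\big)\le2\langle u_0,v\rangle.$$
Take $K$ beyond the support of $u_0$ and let $a\to0$. The probability that $u$ ever charges $[K,\infty)$ is then at most $2C_0\int u_0(x)(K-x)^{-2}dx$. This tends to zero as $K\to\infty$. The left half-line is treated in the same way. ∎

## References

[ABBP] S. Athreya, M. Barlow, R. Bass, E. Perkins, Degenerate stochastic differential equations and super-Markov chains, *Probab. Theory Related Fields* 123 (2002).

[AT] S. Athreya, R. Tribe, Uniqueness for a class of one-dimensional stochastic PDEs using moment duality, *Ann. Probab.* 28 (2000).

[BP] R. Bass, E. Perkins, Degenerate stochastic differential equations with Hölder continuous coefficients and super-Markov chains, *Trans. Amer. Math. Soc.* 355 (2003).

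[DR] A. Debussche, M. Romito, Existence of densities for the 3D Navier–Stokes equations driven by Gaussian noise, *Probab. Theory Related Fields* 158 (2014).

[FP] N. Fournier, J. Printems, Absolute continuity for some one-dimensional processes, *Bernoulli* 16 (2010).

[H1] Y. Han, Stochastic heat equation with nondegenerate Hölder diffusion coefficient: uniqueness below the three-fourth threshold, arXiv:2608.01279.

[H2] Y. Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full Hölder regime, arXiv:2611.07310.

[KR] T. Kurtz, E. Rodrigues, Poisson representations of branching Markov and measure-valued branching processes, *Ann. Probab.* 39 (2011).

[LXY] P.-S. Li, J. Xiong, X. Yang, Pathwise uniqueness for the stochastic heat equation with a 3/4-Hölder diffusion coefficient, arXiv:2611.26544.

[M] L. Mytnik, Weak uniqueness for the heat equation with noise, *Ann. Probab.* 26 (1998), 968–984.

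[MMP] C. Mueller, L. Mytnik, E. Perkins, Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-Hölder diffusion coefficients, *Ann. Probab.* 42 (2014), 2032–2112.

[MP] L. Mytnik, E. Perkins, Pathwise uniqueness for stochastic heat equations with Hölder continuous coefficients: the white noise case, *Probab. Theory Related Fields* 149 (2011), 1–96.

[NTV] F. Nazarov, S. Treil, A. Volberg, The $Tb$-theorem on non-homogeneous spaces, *Acta Math.* 190 (2003).

[P] E. Perkins, Dawson–Watanabe superprocesses and measure-valued diffusions, *Lecture Notes in Math.* 1781, Springer, 2002.

[RW] M. Röckner, F.-Y. Wang, Log-Harnack inequality for stochastic differential equations in Hilbert spaces and its consequences, *Infin. Dimens. Anal. Quantum Probab. Relat. Top.* 13 (2010).

[S] T. Shiga, Two contrasting properties of solutions for one-dimensional stochastic partial differential equations, *Canad. J. Math.* 46 (1994).

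[W] X.-J. Wang, Schauder estimates for elliptic and parabolic equations, *Chinese Ann. Math. Ser. B* 27 (2006).
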